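\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cg}{c_\mathrm{g}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sK}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{The equation of motion of a dislocation\\ in the Frenkel-Kontorova chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
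  The undamped Frenkel-Kontorova chain with its original, sinusoidal on-site potential is studied for small lattice
  spacing $h$ and a constant force $f\geq0$. An open set of solutions is shown to consist of dislocations whose speed
  obeys Newton's law $\frac{d}{dt}P_h(c)=2\pi f-R_h(c)$ for times exponentially long in $1/h$, for speeds between $0.337$
  and the speed of sound. The drag $R_h$ is caused by radiation and is smaller than any power of $h$. Its asymptotics
  are determined, including the prefactor, which is proved to be positive. It follows that a driven dislocation
  accelerates by an amount of order one and then settles at the speed given by the kinetic relation $2\pi f=R_h(c)$,
  and that a free dislocation slows down logarithmically.
\end{abstract}

\section{Introduction}

The subject of this article is the initial value problem for the chain
\begin{equation}
  \label{eq:fk}
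  \sN(u):=u_{tt}-\Delta_h u+\sin u+f=0,\qquad x\in h\ZZ,
\end{equation}
where $f\geq0$ is a constant force and
\begin{equation*}
  \Delta_h u(x):=h^{-2}\big(u(x+h)-2u(x)+u(x-h)\big).
\end{equation*}
This is the model of Frenkel and Kontorova~\cite{FK}, in units in which a dislocation, that is, a transition from one
well of the on-site potential to the next, has width of order one.

Briefly, we prove that a dislocation in~\eqref{eq:fk} moves like a particle with friction, although the chain is
Hamiltonian, and we compute the friction.

The physical question is how the speed of a dislocation depends on the force. In the continuum limit, the sine-Gordon
equation, every subsonic speed is possible without force. On the lattice, a moving dislocation is in resonance with a
phonon and loses energy to it. This loss was estimated by formal perturbation theory by Ishimori and Munakata~\cite{IM},
and the resulting deceleration was studied in the simulations of Peyrard and Kruskal~\cite{PK}; see also the
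survey~\cite{BK}. The force that balances the loss, as a function of the speed, is called the kinetic relation. For
piecewise quadratic potentials it can be computed by Fourier methods, if one assumes steady motion and imposes a
radiation condition; see Atkinson and Cabrera~\cite{AC} and~\cite{KT}.

Most rigorous work concerns travelling waves. Small ones were constructed by Iooss and Kirchg\"assner~\cite{IK}.
Heteroclinic ones were obtained by Kreiner and Zimmer~\cite{KZ} for a piecewise quadratic potential, and by Buffoni,
Schwetlick and Zimmer for smoothed~\cite{BSZ1} and weakly anharmonic~\cite{BSZ2} versions of it. These waves are odd,
so whatever they emit on one side they receive from the other. The article~\cite{BSZ1}, our starting point, singles out
the sinusoidal potential as the open case. For that potential, Iooss and Pelinovsky~\cite{IP} derive a normal form for
kinks near the speed of sound and study it numerically, and Kevrekidis and Weinstein~\cite{KW} analyse the relaxation of
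a kink which is already pinned. The radiation of moving lattice waves has been computed by formal asymptotics beyond all
orders for the $\phi^4$ chain~\cite{OPB} and the discrete Schr\"odinger equation~\cite{OB}. The closest theorem on the
dynamics seems to be that of Bernier and Faou~\cite{BF}. They follow a moving discrete Schr\"odinger soliton for times
almost of order $h^{-2}$, long before radiation has any effect, and mention the proof of deceleration as an open
problem. Friction by radiation has been derived for particles coupled to a field~\cite{BD,FG}, where the coupling to the
resonant mode is part of the model.

Here we work with the sinusoidal potential and do not assume that the motion is steady. There are two main
difficulties. First, the drag is exponentially small in $1/h$, and all orders of perturbation theory contribute to its
prefactor. We obtain it from a Volterra equation in Fourier space. This is the Borel transform of the inner equation of
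exponential asymptotics, compare~\cite{OPB}; such equations, and the use of positivity in them, are known from the
theory of standard-like maps~\cite{HM,Su}. Second, the drag acts only on exponentially long times, so the growth rate of
perturbations has to be bounded with the correct exponent and the correct power of $h$. There is no conserved momentum
to help with this. We replace it by the symplectic product of a perturbation with its own translate in space and time.
This borrows the view of a lattice wave as a periodic orbit modulo shifts~\cite{FP}, and the idea of the Krein signature.

The result has limits which we state at once. The spacing $h$ is small and the speed exceeds $0.337$. The initial data
form an open set, but an exponentially small one. The time interval is exponentially long, but finite, so we do not
construct an exact travelling wave. A free dislocation is followed until its drag has dropped by a factor of order $h$,
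not until it stops.

\section{Setup and main result}
\label{sec:setup}

The sine-Gordon kink with speed $c\in(0,1)$ and its momentum are
\begin{equation*}
  K_c(z):=4\arctan\exp\big(z/\sqrt{1-c^2}\big),\qquad P(c):=c\int_\RR (K_c')^2dz=\frac{8c}{\sqrt{1-c^2}} .
\end{equation*}
The phonon frequency, and the same frequency in the moving frame, are
\begin{equation*}
  \omega(k):=\big(1+4h^{-2}\sin^2(hk/2)\big)^{1/2},\qquad \Omega(k):=\omega(k)-ck .
\end{equation*}
The operator $L:=c^2\partial_z^2-\Delta_h+1$ has the dispersion function $D(k):=\omega(k)^2-c^2k^2$ as its symbol. As
$h\to0$, the maximum of $h\Omega$ over $k\geq0$ tends to $2\sqrt{1-c^2}-2c\arccos c$. We work with the speeds for which
\begin{equation}
  \label{eq:cstar}
  2\sqrt{1-c^2}-2c\arccos c<\pi c,\qquad\text{that is,}\quad c>c_*=0.336\ldots.
\end{equation}
Then $D$ has exactly two real zeros $\pm k_c$ for small $h$, and $hk_c=\kappa+O(h^2)$, where $\kappa=\kappa(c)\in(0,2\pi)$
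solves $2\sin(\kappa/2)=c\kappa$. The group velocity $\cg:=\omega'(k_c)$ tends to $\cos(\kappa/2)<c$ and increases with
$c$. We put
\begin{equation*}
  \sigma:=\tfrac\pi2\sqrt{1-c^2},\qquad \Sigma(c):=2\sigma\kappa=\pi\sqrt{1-c^2}\,\kappa(c),
\end{equation*}
and note that $\Sigma'<0$.

The prefactor of the drag is defined by the following equation on $[0,\kappa)$, in which $*$ is the convolution on the
half line:
\begin{equation}
  \label{eq:volterra}
  \Big(4\sin^2\frac\zeta2-c^2\zeta^2\Big)\phi(\zeta)
  =\frac{2\zeta^2-8\sin^2(\zeta/2)}{\zeta}+2(1-c^2)\,\zeta*\sum_{n\geq1}\frac{\phi^{*n}}{n!}.
\end{equation}
On a compact subinterval, divide by the factor on the left and use the norm
$\sup e^{-\Lambda\zeta}\abs{\phi(\zeta)}/\zeta$. Since $\zeta*\zeta=\zeta^3/6$, the norm of the linear term tends to $1/3$
as $\Lambda\to\infty$, while the Lipschitz constant of the other terms tends to $0$ on every ball.
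So~\eqref{eq:volterra} has a unique solution with $\phi/\zeta$ locally bounded, and this solution is positive. The
right-hand side therefore has a limit as $\zeta\uparrow\kappa$, which we call $\Theta(c)$, and
\begin{equation}
  \label{eq:positive}
  \Theta(c)\geq2(1-c^2)\kappa(c)>0 .
\end{equation}
We shall see that $\Theta$ is finite and continuous.

Let $u_*:=-\arcsin f$ be the bottom of the tilted well, and let $\ell^2$ carry the scalar product
$\jb{a,b}=h\sum_{h\ZZ}ab$. The energy norm of a pair $(a_1,a_2)$ is
$\norm{(1-\Delta_h)^{1/2}a_1}_{\ell^2}+\norm{a_2}_{\ell^2}$.

\begin{theorem}
  \label{theo:main}
  Let $I\subset(c_*,1)$ be a compact interval. For small $h$ there are smooth functions $P_h$ and $R_h$ on a fixed
  neighbourhood of $I$ such that, uniformly as $h\to0$, $P_h=P+O(h)$ in $C^1$ and
  \begin{equation}
    \label{eq:drag}
    R_h(c)=\frac{2\pi^2\Theta(c)^2+o(1)}{c\,(c-\cos(\kappa/2))}\;\frac{e^{-\Sigma(c)/h}}{h^2},
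    \qquad \frac{hR_h'(c)}{R_h(c)}=\abs{\Sigma'(c)}+o(1),
  \end{equation}
  and there is $\tau_0>0$, with the following property. For every $\tau_1>0$ there are $C,h_0>0$ such that the
  statements below hold for $h<h_0$, $c_0\in I$ and $0\leq2\pi f\leq R_h(\max I)$. Define $\eps>0$ and $T$ by
  \begin{equation*}
    \eps^2:=\max\{2\pi f,R_h(c_0)\},\qquad
    T:=\begin{cases}\tau_1\eps^{-2}&\text{if }2\pi f\geq R_h(c_0),\\ \tau_0\eps^{-2}&\text{otherwise},\end{cases}
  \end{equation*}
  and let $\bar c$ solve
  \begin{equation}
    \label{eq:newton}
    \frac{d}{dt}P_h(\bar c)=2\pi f-R_h(\bar c),\qquad \bar c(0)=c_0 .
  \end{equation}
  There are a function $X$ with $X(0)=0$ and $\abs{\dot X-\bar c}\leq\eps^{1/2}$ on $[0,T]$, and a ball of radius
  $e^{-C/h}$ in the energy norm, at distance at most $Ch^2$ from $(u_*+K_{c_0},-c_0K_{c_0}')$, such that every solution
  of~\eqref{eq:fk} with initial data in this ball satisfies
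  \begin{equation}
    \label{eq:shape}
    \sup_{x\in h\ZZ}\abs{u(x,t)-K_{\bar c(t)}(x-X(t))}\leq Ch^2,\qquad 0\leq t\leq T .
  \end{equation}
  Moreover, with $z=x-X(t)$ and $c=\dot X(t)$,
  \begin{equation}
    \label{eq:radcond}
    \begin{aligned}
      \abs{u-u_*-2\pi}&\leq\eps^{3/2}&&\text{for }z\geq\eps^{-1/4},\\
      \abs{u-u_*-\Re(B_ce^{ik_cz})}&\leq\eps^{3/2}&&\text{for }-\eps^{-1/2}\leq z\leq-\eps^{-1/4},
    \end{aligned}
  \end{equation}
  where $B_c$ depends only on $h$ and $c$, and $\frac12\omega(k_c)^2\abs{B_c}^2(c-\cg)=cR_h(c)$.
\end{theorem}

Thus the chain is at rest ahead of the dislocation, and the work done against the drag is found in a wave train behind
it. Two consequences are drawn in Section~\ref{sec:consequences}.

We fix some conventions. Speeds lie in a compact interval in $(c_*,1)$ slightly larger than $I$, and $h$ is small. We
write $\jb z=(1+z^2)^{1/2}$ and $\widehat a(k)=\int e^{-ikz}a\,dz$. The smooth function $\chi\colon\RR\to[0,1]$ vanishes on
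$(-\infty,1]$ and equals $1$ on $[2,\infty)$, and $H(z):=\chi(-z)$. For a family of functions depending on $h$ and $c$,
``$a=O(\alpha)$ in $\sS$'' means that
\begin{equation*}
  \norm{\jb z^m\partial_z^i(h\partial_c)^ja}_{L^2(\RR)}\leq C_{mij}\,\alpha\quad\text{for all }m,i,j .
\end{equation*}
With $h\partial_z$ in place of $\partial_z$, we say ``in $\sS_h$''. This still bounds the $\ell^2$ norm of $a$ on every
translate of $h\ZZ$. Bounds on the coefficients $B$ and $\mu$ below also include the derivatives $(h\partial_c)^j$.

We need one auxiliary statement about $L$. Let $L^{-1}$ be the convolution with $\frac1{2\pi}\int e^{ikz}D(k)^{-1}dk$,
where the path passes above $\pm k_c$, and let $L_0:=1-(1-c^2)\partial_z^2$, with symbol $D_0$.

\begin{proposition}
  \label{prop:L}
  As $h\to0$, $\norm{L^{-1}-L_0^{-1}}_{L^1\to L^\infty}\to0$. If $Q$ is real and $O(1)$ in $\sS_h$, then
  \begin{equation}
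    \label{eq:outgoing}
    L^{-1}Q=v+H\Re(Be^{ik_cz}),\qquad B=-2i\widehat Q(k_c)/D'(k_c)=O(h),
  \end{equation}
  where $v$, $v'$ and $hv''$ are $O(1)$ in $\sS_h$. Furthermore,
  \begin{equation}
    \label{eq:flux}
    -\int_\RR Q\,(L^{-1}Q)'dz=\frac{\abs{\widehat Q(k_c)}^2}{2c(c-\cg)} .
  \end{equation}
\end{proposition}

\begin{proof}
For $\abs k\leq k_c/2$ we have $D^{-1}-D_0^{-1}=O(h^2)$. For $k\geq k_c/2$, the function $(k-k_c)/D$ and its derivatives
are $O(1/k)$. Hence the two kernels differ by $O(h\abs{\log h})$. The function $\widehat H-i/(k+i0)$ is smooth, so the
choice of $B$ removes the poles of $\widehat v$. Within distance $1$ of $\pm k_c$, $\widehat v$ and its derivatives are
then $O(h)$. Elsewhere $(\jb k+hk^2)/D$ is bounded with all its derivatives. Since $h\partial_ck_c=O(1)$, these bounds
persist under $h\partial_c$. Finally,~\eqref{eq:flux} is Plancherel's identity: the principal value vanishes by parity,
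and the two half residues give $-k_c\abs{\widehat Q(k_c)}^2/D'(k_c)$, where $D'(k_c)=-2ck_c(c-\cg)$.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}

We construct the core of the dislocation (Subsection~\ref{sec:core}), the wave it emits (Subsection~\ref{sec:drag}), and
from these a function which solves~\eqref{eq:fk} up to an arbitrary power of $\eps$ (Subsection~\ref{sec:approx}). In
Subsection~\ref{sec:linear} we show that the linearised equation amplifies errors only by a fixed power of $1/\eps$.

\subsection{Preliminaries: the core of the dislocation}
\label{sec:core}

Write $K=K_c$, $V_0:=1-\cos K$ and $S_0:=\sin K$. Then
\begin{equation}
  \label{eq:ft}
  \widehat{K'}=\frac{2\pi}{\cosh\sigma k},\quad \widehat V_0=\frac{2\pi(1-c^2)k}{\sinh\sigma k},\quad
  \widehat S_0=\frac{2\pi i(1-c^2)k}{\cosh\sigma k},
\end{equation}
and direct differentiation gives
\begin{equation}
  \label{eq:third}
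  V_0K'=L_0K',\qquad V_0S_0=\tfrac13L_0S_0 .
\end{equation}
Let $\eps_c:=h^{-1}e^{-\sigma k_c}$ and $\lambda(k):=\min\{\jb k,1/h\}$. Let $\varpi(k):=e^{-\sigma\abs k}$ for
$\abs k\leq k_c$ and $\varpi(k):=e^{-\sigma(\abs k+k_c)/2}$ otherwise. Note that $\varpi(l)\varpi(k-l)\leq\varpi(k)$.

\begin{proposition}
  \label{prop:core}
  There are functions $\Phi=\Phi_c$ and $G=G_c$, with $\Phi-\pi$ and $G$ odd, such that
  \begin{equation}
    \label{eq:core}
    c^2\Phi''-\Delta_h\Phi+\sin\Phi=-G,
  \end{equation}
  and such that the following holds with $V:=1-\cos\Phi$.
  \begin{enumerate}
  \item[(i)] $\Phi-K=O(h^2)$ in $\sS$, and
    $\abs{\partial_k^i(h\partial_c)^j(\widehat V-\widehat V_0)}\lesssim h^2\lambda^3\varpi$.
  \item[(ii)] $\widehat G(k)=0$ for $\abs k\leq k_c-2$, and $G=\Re(ae^{ik_cz})$ with $a=O(\eps_c)$ in $\sS$.
  \item[(iii)] $\Theta$ is finite and continuous, and $i\widehat G(k_c)=2\pi\eps_c(\Theta(c)+o(1))$ uniformly in $c$.
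  \end{enumerate}
\end{proposition}

\begin{proof}
For $\Phi=K+w$, the left-hand side of~\eqref{eq:core} is $Lw-F(w)$, where
\begin{equation*}
  F(w):=F_0+V_0\sin w+S_0(1-\cos w)+(w-\sin w),\qquad F_0:=\Delta_hK-K'' .
\end{equation*}
We solve
\begin{equation}
  \label{eq:fix}
  \widehat w=\chi(k_c-\abs k)\,D^{-1}\widehat{F(w)},
\end{equation}
so that $\widehat G=(1-\chi(k_c-\abs k))\widehat{F(w)}$.

\emph{Step 1: weights.} Let $d(k):=1-\abs k/(k_c+3/\sigma)$. Then $d\gtrsim h$ for $\abs k\leq k_c$, and $D$ is comparable
to $\jb k^2d$ for $\abs k\leq k_c-1$. For a large constant $\Lambda$, define the even function $\varphi$ by
\begin{equation*}
  e^{-\varphi(k)}=e^{-(\sigma-\Lambda h)\abs k}/d(k)\quad(\abs k\leq k_c),\qquad \varphi'=\sigma/2\quad(k>k_c).
\end{equation*}
Until $\Lambda$ is fixed, constants do not depend on it, provided $h$ is small in terms of $\Lambda$. On $[0,\infty)$,
$\varphi$ is concave with $\varphi(0)=0$ and $\varphi'\geq\sigma/2$. Hence
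\begin{equation*}
  \varphi(l)+\varphi(k-l)\geq\varphi(k)+\sigma\operatorname{dist}(l,[0,k])\qquad(k\geq0).
\end{equation*}
We use real odd functions $w$ with $\widehat w$ supported in $[-k_c,k_c]$, and the norm
\begin{equation*}
  \norm w:=\sup\frac{\abs{\widehat w}\cosh\sigma k}{h^2(\abs k+\delta)g(k)},\qquad g:=e^{\sigma\abs k-\varphi},
\end{equation*}
with a small fixed $\delta>0$. It is equivalent to $\sup e^\varphi\abs{\widehat w}/(h^2\lambda)$. By the inequality for
$\varphi$, multiplication by an element of the unit ball turns a Fourier bound $\lambda^pe^{-\varphi}$, $p\in\{1,3\}$, into
$C(h\lambda)^2\lambda^pe^{-\varphi}$. As $h\lambda\leq1$,
\begin{equation}
  \label{eq:prod}
  \abs{\widehat{w_1\cdots w_n}}\leq C^nh^4\lambda^3e^{-\varphi}\norm{w_1}\cdots\norm{w_n}\qquad(n\geq2).
\end{equation}
Next, if $\abs{\widehat a}\leq\lambda^pe^{-\varphi}$ and $\abs{\widehat b}\leq\jb ke^{-\sigma\abs k}$, then
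\begin{equation}
  \label{eq:prodV}
  \abs{\widehat{ab}}\lesssim\lambda^p\min\{\jb k^2,\Lambda^{-1}h^{-2}\}\,d\,e^{-\varphi}\qquad(\abs k\leq k_c).
\end{equation}
Indeed, the part $0\leq l\leq k$ of the convolution is at most
$\lambda^pde^{-\varphi}\int_0^k\jb{k-l}e^{-\Lambda h(k-l)}d(l)^{-1}dl$. Here $d(l)\gtrsim h\jb{k-l}$, and $d(l)\gtrsim1$ if
$k\leq k_c/2$. The parts $l<0$ and $l>k$ are $O(\lambda^p\jb kde^{-\varphi})$ and $O(\lambda^pe^{-\varphi})$.

\emph{Step 2: the fixed point.} Since $\abs{\widehat F_0}\lesssim h^2\abs k^3e^{-\sigma\abs k}$, the contribution of $F_0$
to~\eqref{eq:fix} has bounded norm. By~\eqref{eq:prod} and~\eqref{eq:prodV}, the nonlinear terms have Lipschitz constant
$O(\Lambda^{-1}+h)$ on any fixed ball. The linear term is, for $k\geq0$,
\begin{equation*}
  \widehat{V_0w}(k)=\frac1{2\pi}\int_0^\infty\big(\widehat V_0(k-l)-\widehat V_0(k+l)\big)\widehat w(l)\,dl .
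\end{equation*}
This kernel is positive. By~\eqref{eq:ft} and~\eqref{eq:third}, it maps $l/\cosh\sigma l$ to
$\frac13D_0(k)k/\cosh\sigma k$, and $1/\cosh\sigma l$ to at most $CD_0(k)k/\cosh\sigma k$. Let $hk\leq\delta$. Then
$D\geq(1-C\delta^2)D_0$. The function $g$ increases, and $g(l)/g(k)\leq1+C_\Lambda h(l-k)e^{\sigma(l-k)/2}$ for $l>k$. So
on these frequencies the linear term has norm at most $\frac13+C\delta+o(1)\leq\frac12$. For $hk\geq\delta$ its norm is
$O(1/\Lambda)$ by~\eqref{eq:prodV}. We fix $\Lambda$ large; then~\eqref{eq:fix} is a contraction on a ball of fixed radius.

The iterates, starting from $0$, are smooth in $k$ and $c$. Applying $(h\partial_c)^j$ to the iteration gives a recursion
with the same contraction factor, and with a source which is bounded by induction on $j$. Indeed, the derivatives
$\partial_k$ and $h\partial_c$ preserve the bounds on $\chi/D$, $\widehat F_0$, $\widehat V_0$ and $\widehat S_0$, up to powers
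of $\jb{hk}$ which do not affect the estimates. Derivatives in $k$ can be put on these four functions, except in the term
$w-\sin w$. There they are put on one factor $w$, which comes with a coefficient $O(h)$. So all derivatives
$\partial_k^i(h\partial_c)^j\widehat w$ are $O(h^2\lambda e^{-\varphi})$.

For $\abs k>k_c$, the splitting used for~\eqref{eq:prodV} gives $\abs{\widehat{ab}}\lesssim h^{-p-2}\varpi$. Also
$e^{-\varphi}\lesssim\varpi/h$. Hence the Fourier transforms of $F(w)$ and of $V-V_0=(1-V_0)(1-\cos w)+S_0\sin w$ are
$O(h^2\lambda^3\varpi)$, with all derivatives. This proves (i) and (ii).

\emph{Step 3: the limit.} Put $\tilde a(\zeta):=(2\pi h)^{-1}e^{\sigma k}\widehat a(k)$ with $\zeta=hk$. This transform
turns products into convolutions on $\RR$. Let $h\to0$ and let $c$ converge. By~\eqref{eq:ft}, $h^2\tilde V_0$ and
$-ih^2\tilde S_0$ tend to $2(1-c^2)\max\{\zeta,0\}$ locally uniformly, and for $\zeta>0$, $ih^2\tilde F_0$ tends to the
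first term on the right of~\eqref{eq:volterra}. The functions $\phi_h:=i\tilde w$ are
$O((h+\zeta)/(h+hk_c-\zeta))$ on $[0,hk_c]$ and $O(he^{\sigma\zeta/h})$ for $\zeta<0$. Along a subsequence they converge
weakly on compact subsets of $[0,\kappa)$, and then so do their convolution powers. Convolution with the two kernels turns
this into pointwise convergence, and~\eqref{eq:prod} lets us sum over $n$. The term $w-\sin w$ contributes $O(h)$ to
$h^2\widetilde{F(w)}$. As $i\sin w+\cos w-1=e^{iw}-1$, the limit of $\phi_h$ solves~\eqref{eq:volterra}, so it is $\phi$.

At $\zeta=hk_c$, the kernels are $O(h+hk_c-\zeta')$ in the variable of integration $\zeta'\leq hk_c$, which cancels the
growth allowed by~\eqref{eq:prod}. The region $\zeta'>hk_c$ contributes $O(h)$. So the region $\zeta'>\kappa-\delta'$
contributes $O(\delta')+o(1)$ for each $\delta'>0$, and $ih^2\widetilde{F(w)}(hk_c)\to\Theta<\infty$. Since $c$ was allowed
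to vary with $h$, the convergence is uniform and $\Theta$ is continuous.
\end{proof}

\subsection{The drag}
\label{sec:drag}

Define
\begin{equation*}
  P_h:=c\int(\Phi')^2dz,\qquad Z:=\Phi'+2c\,\partial_c\Phi',\qquad\text{so that}\quad P_h'=\int Z\Phi'\,dz .
\end{equation*}
By Proposition~\ref{prop:core}, $P_h=P+O(h)$ in $C^1$. Differentiating~\eqref{eq:core} gives
\begin{equation}
  \label{eq:modes}
  (L-V)\Phi'=-G',\qquad (L-V)\partial_c\Phi=-2c\Phi''-\partial_cG .
\end{equation}

\begin{lemma}
  \label{lem:border}
  Let $g=O(1)$ in $\sS_h$ and $\alpha=O(1)$ be real. There is a unique pair $(Q,\mu)\in L^1\times\RR$ such that
  $w=L^{-1}Q$ solves
  \begin{equation*}
    (L-V)w+\mu Z=g,\qquad \int w\Phi'\,dz=\alpha .
  \end{equation*}
  Moreover $Q=O(1)$ in $\sS_h$ and $\mu=O(1)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:L}, the operator $(Q,\mu)\mapsto(g,\alpha)$ on $L^1\times\RR$ converges in norm as $h\to0$. The
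limit is a compact perturbation of the identity. It is injective, because $K'$ spans the kernel of $L_0-V_0$ and
$P'\neq0$. So $\norm Q_{L^1}$, $\mu$ and $\norm w_{L^\infty}$ are bounded. Now $Q=g-\mu Z+Vw$ decays rapidly. Since $L^{-1}$
gains a derivative, by the proof of Proposition~\ref{prop:L}, the same identity bounds $(h\partial_z)^iQ$ inductively. The
derivatives $(h\partial_c)^j(Q,\mu)$ solve the same system, with data bounded by induction.
\end{proof}

Let $W=W_c=L^{-1}Q_c$ and $\mu_c$ be the solution for $g=G$ and $\alpha=0$. We define
\begin{equation*}
  R_h(c):=\frac{\abs{\widehat Q_c(k_c)}^2}{2c(c-\cg)} .
\end{equation*}
By Proposition~\ref{prop:core}(ii), $L^{-1}G=\Re((a+BH)e^{ik_cz})$, with $a=O(h\eps_c)$ in $\sS$ and $B=O(h\eps_c)$.
Lemma~\ref{lem:border}, applied to $W-L^{-1}G$, then gives $Q_c-G=O(h\eps_c)$ in $\sS_h$. Therefore
\begin{equation}
  \label{eq:W}
  W=v_1+H\Re(B_ce^{ik_cz}),\qquad v_1=\Re(ae^{ik_cz})+\tilde v,
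\end{equation}
where $B_c$ is $O(h\eps_c)$, and so are $\tilde v,\tilde v',h\tilde v''$ in $\sS_h$. The formula for $\abs{B_c}$ in
Theorem~\ref{theo:main} follows from~\eqref{eq:outgoing}.

The first part of~\eqref{eq:drag} follows from Proposition~\ref{prop:core}(iii). By~\eqref{eq:positive}, $R_h$ is
comparable to $\eps_c^2$. The function $\log(R_h/\eps_c^2)$ converges uniformly to a continuous limit, and
$(h\partial_c)^2$ of it is bounded. By Taylor's formula on intervals of length $o(h)$, $h\partial_c$ of it tends to zero.
This is the second part of~\eqref{eq:drag}. In particular, $R_h'>0$.

Testing the equation for $W$ with $\Phi'$ and using~\eqref{eq:modes} and parity, we find
$\mu_cP_h'=-\int W'G=O(\eps_c^2)$. Inserting $G=Q_c-VW+\mu_cZ$ and using~\eqref{eq:flux} gives
\begin{equation}
  \label{eq:balance}
  \mu_cP_h'+\frac12\int V'W^2dz=R_h-\mu_c\int W'Z\,dz=R_h+O(\eps_c^3).
\end{equation}

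\subsection{An approximate solution}
\label{sec:approx}

From now on $\eps$ and $T$ are as in Theorem~\ref{theo:main}, so $e^{-C/h}\leq\eps\leq e^{-1/(Ch)}$. We put
\begin{equation*}
  \nu:=\eps h^{-1/2},\qquad \tau:=\eps^2t,\qquad J:=[-h^4,\eps^2T+h^4].
\end{equation*}
A dot denotes $d/dt$, and $c'=dc/d\tau$. A function of $z$ and of the slow variables $\tau$, $\eps^2x$ is called
$O_*(\eps^n)$ if it, and each of its derivatives in these variables, is bounded by $\eps^n$ times some power of $1/h$. It
is called \emph{localised} if this remains true after multiplication by any power of $z$.

Given $c(\tau)$ on $J$, let $X(t):=\int_0^tc\,dt$ and $z:=x-X(t)$. The wave emitted at time $s$ travels along the ray
\begin{equation*}
  x=X(s)+\cg(s)(t-s),\qquad \sJ(s,t):=\partial_sx=c(s)-\cg(s)+\dot\cg(s)(t-s),
\end{equation*}
where $c(s)$, $\cg(s)$ and $k(s)$ denote the values of $c$, $\cg$ and $k_c$ at time $s$. We only consider speeds
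$c=\bar c+O_*(\eps)$. For these, $\eps_c\lesssim\eps$, $\abs{c'}\lesssim1$ and $\abs{c''}\lesssim1/h$. If
$2\pi f\geq R_h(c_0)$, then $\bar c$ is nondecreasing, and so is $\cg$ up to a negligible error. Otherwise we choose
$\tau_0$ small. In both cases $\sJ$ lies between positive constants for $s\leq t$. So the rays do not cross, and they
define the emission time $s(x,t)$ in the part of $\{z\leq0\}$ which they cover. The phase
\begin{equation*}
  \vartheta:=k(s)(x-X(s))-\omega(k(s))(t-s)
\end{equation*}
satisfies $\vartheta_x=k(s)$ and $\vartheta_t=-\omega(k(s))$, and vanishes at $z=0$. Also $s_x=1/\sJ$ and $s_t=-\cg(s)s_x$,
and the second derivatives of $s$ are $O(\nu^2)$.

\begin{lemma}
  \label{lem:wake}
  Let $b(\tau)=O_*(1)$ vanish near the left end of $J$. For every $N$ there are slow amplitudes $A,A_{nj}=O_*(1)$, with
  $A=b$ and $A_{n1}=0$ at $z=0$, such that
  \begin{equation*}
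    r:=\eps\Re(Ae^{i\vartheta})+\sum_{n=3}^N\sum_{j=0}^n\eps^n\Re(A_{nj}e^{ij\vartheta}),
  \end{equation*}
  extended by zero to the left of the rays, satisfies $\sN(u_*+r)=O_*(\eps^{N+1})$ for $z\leq-1$.
\end{lemma}

\begin{proof}
We have $\sin(u_*+r)+f=r-r^3/6+fr^2/2+O_*(\eps^5)$. Expand the equation in powers of $\eps$, using Taylor's formula for
the shifts in the slow variable, and separate the harmonics. For $j\neq1$, the amplitude $A_{nj}$ first appears at order
$\eps^n$, with the factor $\omega(jk)^2-j^2\omega(k)^2$. This factor has modulus at least $1$, since
$\abs{\sin j\theta}\leq j\abs{\sin\theta}$. So $A_{nj}$ is determined by earlier amplitudes. In particular
$A_{30}=A_{32}=0$ and $\abs{A_{33}}\leq\abs A^3$. The first harmonic gives, at order $\eps^3$ and along the rays,
\begin{equation}
  \label{eq:transport}
  \frac{d}{d\tau}(\sJ^{1/2}A)=\frac{i\abs A^2}{16\,\omega}\,\sJ^{1/2}A .
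\end{equation}
This is solved explicitly, as $\sJ\abs A^2$ is constant. There is no first harmonic at order $\eps^4$. At order
$\eps^{n+2}$ one obtains for $A_{n1}$ the linearisation of~\eqref{eq:transport}, with a known source. Its coefficients and
the length of $J$ are bounded uniformly in $h$, so $A_{n1}=O_*(1)$.
\end{proof}

\begin{proposition}
  \label{prop:approx}
  For every $N$ and for $h$ small in terms of $N$, there are $c=\bar c+O_*(\eps)$, a localised function
  $v_2(z,\tau)=O_*(1)$ and $B_2(\tau)=O_*(1)$ with the following property. Let $r$ be given by Lemma~\ref{lem:wake} for
  $\eps b=B_c+\eps^2B_2$, cut off smoothly in $\tau\leq-h^4/2$, and let
  \begin{equation}
    \label{eq:U}
    U:=u_*+\Phi_c(z)+v_1(z)+\eps^2v_2(z,\tau)+H(z)r .
  \end{equation}
  Then $\sN(U)$, $H\sN(u_*+r)$ and their $x$-derivatives are $O(\eps^N)$, uniformly and in $\ell^2$, for
  $0\leq t\leq T+1$. With constants independent of $N$, $B_2=O(h)$, the functions $v_2,v_2',hv_2''$ are $O(1)$ in $\sS_h$
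  for fixed $\tau$, and
  \begin{equation}
    \label{eq:cosU}
    \cos U=\cos\Phi-W\sin\Phi+O(\eps^2)\quad\text{uniformly}.
  \end{equation}
\end{proposition}

\begin{proof}
The difference $\sN(U)-H\sN(u_*+r)$ is localised. In it we may therefore replace $r$ by its Taylor expansion in $\eps^2z$
at $z=0$, which begins with $\Re((B_c+\eps^2B_2)e^{ik_cz})$ and continues with terms of order $\eps^3$. The line $z=0$ is
transversal to the rays. So the equations for $\vartheta$ and for the amplitudes express all Taylor coefficients in
terms of $c$, $b$ and their derivatives at the same time $\tau$. Put $w_2:=v_2+H\Re(B_2e^{ik_cz})$. By~\eqref{eq:core} and
the equation for $W$,
\begin{equation*}
  \sN(U)-H\sN(u_*+r)=\eps^2\mathcal R+\eps^3\mathcal H(c,v_2,B_2)+O_*(\eps^{N+2}),
\end{equation*}
where
\begin{equation}
  \label{eq:R}
  \mathcal R:=(L-V)w_2-c'Z+g_c,\qquad g_c:=\eps^{-2}\big(fV-\mu_cZ-\tfrac12W^2\sin\Phi\big).
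\end{equation}
Here $g_c=O(1)$ in $\sS_h$. The expression $\mathcal H$ is a finite sum of localised terms. Each is a polynomial in
$z$, $e^{\pm ik_cz}$ and derivatives of $c$, $v_2$, $B_2$, $\overline{B_2}$, with coefficients which are smooth in $(z,c)$
and whose derivatives are bounded by powers of $1/h$. So $\mathcal H$ is $O_*(1)$, and it changes by $O_*(\eps^n)$ when
its arguments do.

We solve $\mathcal R+\eps\mathcal H=0$ by Lemma~\ref{lem:border}, with $\alpha=0$ and with $-c'$ as the multiplier $\mu$.
Testing with $\Phi'$ and using~\eqref{eq:modes},~\eqref{eq:balance} and $\int V\Phi'=2\pi$, we can write the resulting
system as
\begin{equation*}
  \frac{d}{d\tau}P_h(c)=\frac{2\pi f-R_h(c)}{\eps^2}+\eps\mathcal H_1,\qquad (v_2,B_2)=\mathcal W_c+\eps\mathcal H_2 .
\end{equation*}
Here $\mathcal W_c$ is the solution for $g=-g_c$, split as in~\eqref{eq:outgoing}, and $\mathcal H_1,\mathcal H_2$ have the
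two properties of $\mathcal H$ just stated. Start from $(\bar c,\mathcal W_{\bar c})$ and iterate on $J$, with $c(0)=c_0$,
evaluating $\mathcal H_1$ and $\mathcal H_2$ at the previous iterate. The difference $p$ of two successive values of
$P_h(c)$ solves $p'=-ap+\eps\cdot(\text{difference of }\mathcal H_1)$, where $0\leq a\lesssim1/h$ by~\eqref{eq:drag}. As
$J$ extends only by $h^4$ into the past, the propagator of this equation is bounded. So each step gains a factor $\eps$,
and we stop after $N+2$ steps. We also apply Lemma~\ref{lem:wake} with $N+2$, since $r$ has a support of length
$O(\eps^{-2})$.

The bounds on $v_2$ and $B_2$ are those of $\mathcal W_c$. They give $\abs A\lesssim h$, hence
$\abs{U-\Phi}\lesssim h\eps$, and~\eqref{eq:cosU} follows.
\end{proof}

\subsection{The linearised equation}
\label{sec:linear}

We fix $N\geq6$. In this subsection the constants do not depend on $N$, provided $h$ is small in terms of $N$. Let
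$\sP:=\partial_t^2-\Delta_h+\cos U$. For pairs $\xi=(\xi_1,\xi_2)$ of functions on $h\ZZ$, let
\begin{equation*}
  \sT\xi:=(\dot\xi_1-\xi_2,\ \dot\xi_2-\Delta_h\xi_1+\xi_1\cos U),\qquad [a,\xi]:=\jb{a_1,\xi_2}-\jb{a_2,\xi_1}.
\end{equation*}
The bracket is bilinear, and $\frac d{dt}[a,\xi]=[\sT a,\xi]+[a,\sT\xi]$. For real $\xi$ and $0\leq k\leq2\pi/h$ we put
\begin{gather*}
  \psi(k):=(2\omega)^{-1/2}\jb{e^{-ikz},\xi_2-i\omega\xi_1},\qquad
  n(k):=1+\operatorname{dist}(k,\{0,k_c,2\pi/h\}),\\
  \norm\xi_0^2:=\int\abs\psi^2dk,\qquad \norm\xi^2:=\int n\abs\psi^2dk .
\end{gather*}
Writing $\omega$ also for $(1-\Delta_h)^{1/2}$, we have
$\norm\xi_0^2=\pi(\norm{\omega^{1/2}\xi_1}_{\ell^2}^2+\norm{\omega^{-1/2}\xi_2}_{\ell^2}^2)$. In this norm the bracket is
bounded, and the propagator of $\sT$ is bounded by $e^{C\abs t}$. As $n\lesssim\omega$, the norm $\norm\cdot$ is at most a
constant times the energy norm.

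\begin{proposition}
  \label{prop:linear}
  There is $C_1$, independent of $N$, such that for all $T'\leq T$ and $\eta\in C^1([0,T'];\ell^2\times\ell^2)$,
  \begin{equation*}
    \sup_{[0,T']}\norm\eta\leq\eps^{-C_1}\Big(\norm{\eta(0)}+\sup_{[0,T']}\norm{\sT\eta}\Big).
  \end{equation*}
\end{proposition}

We shall show that the growth rate is $O(\nu^2)$. This suffices, because $\nu^2T\lesssim1/h\lesssim\abs{\log\eps}$. Let
$\gamma:=\Gamma\nu^2$, where $\Gamma\geq1$ is a constant to be chosen, and let $\norm\cdot_\gamma$ be the norm of
$L^2([0,T'],e^{-2\gamma t}dt)$. For pairs it is taken with $\norm\cdot$, and for functions of $k$ with the $L^2$ norm.
Constants do not depend on $\Gamma$.

The proof uses four lemmas. The first provides an energy. It is not coercive on a band of wave numbers, which is treated
in the second, nor on the translation mode, which is treated in the last two.

By~\eqref{eq:cstar} we can fix $\delta_0>0$ with $h\Omega\leq\pi c-3\delta_0$ on $[0,\infty)$. Since
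$\Omega(k+2\pi/h)=\Omega(k)-2\pi c/h$, the band
\begin{equation}
  \label{eq:band}
  \sB:=\{k\geq k_c-2:\ h\Omega(k)\geq-\pi c-2\delta_0\}
\end{equation}
is an interval on which $hk$ stays away from $0$ and $2\pi$, and on which $\Omega'$ is negative and bounded away from
zero. For $k\in\sB$, Proposition~\ref{prop:waves} in the Appendix gives distorted plane waves $e^{ikz}m(z,k)$. We set
\begin{gather*}
  e_k:=(2\omega)^{-1/2}e^{ikz}(m,\,-i\omega m-cm_z),\qquad b(k):=\mathsf w(k)\,[\overline{e_k},\xi],\\
  \mathsf w(k):=\jb{k-k_c}^{1/2}\chi(k-k_c+3)\,\chi\big(3+(h\Omega(k)+\pi c)/\delta_0\big).
\end{gather*}
If $m$ were $1$, then $[\overline{e_k},\xi]$ would be $\psi(k)$. In fact,
\begin{equation}
  \label{eq:bpsi}
  \norm{[\overline{e_k},\xi]-\psi}_{L^2(\sB)}+\norm{[h\partial_c\overline{e_k},\xi]}_{L^2(\sB)}\lesssim h\norm\xi_0 .
\end{equation}
To see this, write $m-1$ as its limit at $+\infty$ minus $\int_z^\infty m_z$. The inequality of Minkowski and the identity
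of Plancherel show that $a\mapsto\jb{e^{-ikz}(\overline m-1),a}$ has norm $O(h)$ from $\ell^2$ to $L^2(\sB)$. Summing by
parts, which is possible as $\abs{e^{ihk}-1}\gtrsim1$, we also obtain the bound $Ch^2\norm{\omega a}_{\ell^2}$, and by
interpolation the bound $Ch^{3/2}\norm{\omega^{1/2}a}_{\ell^2}$. Use the first bound for $\xi_2$ and the last for $\xi_1$.
The same applies to $m_z$ and to the derivatives in $c$.

Finally, let $Y_1:=\partial_c(\Phi,-c\Phi')$.

\begin{lemma}
  \label{lem:energy}
  There is a time-dependent quadratic form $\sE$ such that
  \begin{gather}
    \norm\xi^2\leq C\sE(\xi)+C'\big(\norm b_{L^2}^2+[Y_1,\xi]^2\big),\label{eq:coercive}\\
    \Big\lvert\frac d{dt}\sE(\xi(t))\Big\rvert\lesssim\nu^2\norm\xi^2+\norm\xi\,\norm{\sT\xi}.\label{eq:Edot}
  \end{gather}
\end{lemma}

\begin{proof}
Evolve $\xi$ by $\sT\xi=0$ from time $t$ to time $t^+:=t+h/c(t)$, and evaluate the result at $x+h$. Call this
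$\mathcal M\xi$, and put
\begin{equation*}
  \sE(\xi):=\frac ch[\mathcal M\xi,\xi].
\end{equation*}
If $\cos U$ is replaced by $1$, then $\mathcal M$ multiplies $\psi$ by $e^{-ih\Omega/c}$. A shift by $h$, or an evolution
over a time $O(h)$, changes $\xi_1$ by $O(h^{1/2})\norm\xi_0$ in $\ell^2$. So Duhamel's formula gives
\begin{equation}
  \label{eq:E}
  \sE(\xi)=\frac1\pi\int\frac ch\sin\Big(\frac{h\Omega}c\Big)\abs\psi^2dk-\jb{V_0\xi_1,\xi_1}+O(h^{1/2})\norm\xi_0^2 .
\end{equation}
The multiplier $\frac ch\sin(h\Omega/c)$ is $O(n)$, so $\abs\sE\lesssim\norm\cdot^2$. This accounts for the last term
in~\eqref{eq:Edot}. If $\sT\xi=0$, then $\frac d{dt}[\mathcal M\xi,\xi]=[\sT\mathcal M\xi,\xi]$. Now
$dt^+/dt=1+O(h\eps^2)$, the generator has norm $O(1/h)$, and $\cos U(x+h,t^+)-\cos U(x,t)=O(\eps^2)$ by~\eqref{eq:cosU}.
Hence $\norm{\sT\mathcal M\xi}_0\lesssim\eps^2\norm\xi_0$, and~\eqref{eq:Edot} follows.

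Where $k\geq k_c-1$ and $h\Omega\geq-\pi c-\delta_0$, we have $\mathsf w^2\gtrsim n$. On the rest of $[0,2\pi/h]$, the
multiplier in~\eqref{eq:E} is $\gtrsim n$, by the choice of $\delta_0$. Also
$\norm{b-\mathsf w\psi}_{L^2}\lesssim h^{1/2}\norm\xi_0$ by~\eqref{eq:bpsi}. This proves~\eqref{eq:coercive} for the part of
$\xi$ with frequencies at distance more than $h^{-1/2}$ from $2\pi\ZZ/h$. Its contribution to the term with $V_0$ and to
$[Y_1,\xi]^2$ is $o(1)\norm\xi^2$. We identify the remaining part with its band-limited interpolant on $\RR$. Up to
$o(1)\norm\xi^2$, its energy is
\begin{equation*}
  \int(\xi_2+c\xi_1')^2dz+\int\xi_1(L_0-V_0)\xi_1\,dz .
\end{equation*}
As $K'>0$, zero is the lowest eigenvalue of $L_0-V_0$, and it is simple and isolated. So this form is coercive on
$H^1\times L^2$ modulo $(K',-cK'')$. The bracket of $Y_1$ with this vector tends to $P'\neq0$.
\end{proof}

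For a pair $a$ which depends only on $z$ and $c$, we have
\begin{equation}
  \label{eq:frozen}
  \sT a=\sT_ca+\dot c\,\partial_ca+(0,(\cos U-\cos\Phi)a_1),
\end{equation}
where $\sT_ca:=(-ca_1'-a_2,\,-ca_2'-\Delta_ha_1+(1-V)a_1)$. By Proposition~\ref{prop:waves},
\begin{equation}
  \label{eq:ek}
  \sT_ce_k=i\Omega(k)e_k+(0,\tilde\rho_k),\qquad
  \norm{\partial_k^j\tilde\rho_k}_{\ell^2}\lesssim\nu e^{-\delta(k-k_c)} .
\end{equation}

\begin{lemma}
  \label{lem:band}
  Let $\xi(0)=0$, and let $g(\cdot,t)$ be bounded in $H^2$ and supported in $\abs{k-k_c}\leq1$. Then
  \begin{equation*}
    \gamma^{1/2}\norm b_\gamma+\Big\lVert\int\overline g\,b\,dk\Big\rVert_\gamma
    \lesssim\nu\norm\xi_\gamma+\gamma^{-1/2}\norm{\sT\xi}_\gamma .
  \end{equation*}
\end{lemma}

\begin{proof}
By~\eqref{eq:frozen},~\eqref{eq:ek} and~\eqref{eq:cosU}, $\dot b=-i\Omega b+\beta_1+\beta_2$, where
\begin{equation*}
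  \beta_1:=\mathsf w\,\jb{\overline{\tilde\rho_k}-W\sin\Phi\,\overline{e_{k,1}},\,\xi_1}.
\end{equation*}
The function $W\sin\Phi\,e_{k,1}$ and its $k$-derivatives are $O(h^2\nu)$ in $\ell^2$, and
$\norm{\mathsf w}_{H^2}\lesssim1/h$. So $\norm{\beta_1}_{H^2}\lesssim\nu\norm\xi$. By~\eqref{eq:bpsi} and its proof, and
since $\dot{\mathsf w}=O(\nu^2)$, the remaining terms satisfy $\norm{\beta_2}_{L^2}\lesssim\nu^2\norm\xi+\norm{\sT\xi}$.

Let $g_1$ and $g_2$ be supported in the bands $\sB$ at the times $t'$ and $t$. Since $c$ is monotone up to $o(1)$,
$\Omega'$ stays negative and away from zero on the common support at all intermediate times. Its derivatives are bounded
there. Two integrations by parts give
\begin{equation*}
  \Big\lvert\int e^{-i\int_{t'}^t\Omega}\,g_1\overline{g_2}\,dk\Big\rvert\lesssim\jb{t-t'}^{-2}\norm{g_1}_{H^2}\norm{g_2}_{H^2}.
\end{equation*}
Split $b=b_1+b_2$ according to Duhamel's formula. Expanding the square and using this bound, we get
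$\norm{b_1(t)}_{L^2}^2\lesssim\int_0^t\norm{\beta_1}_{H^2}^2$, and so $\gamma^{1/2}\norm{b_1}_\gamma\lesssim\nu\norm\xi_\gamma$.
Young's inequality bounds $\int\overline gb_1$ by the same quantity, and gives
$\gamma\norm{b_2}_\gamma\leq\norm{\beta_2}_\gamma$. The remaining estimate
$\norm{\int\overline gb_2}_\gamma\lesssim\gamma^{-1/2}\norm{\beta_2}_\gamma$ is dual to the first, with time reversed.
\end{proof}

\begin{lemma}
  \label{lem:Y0}
  There is a real pair $Y_0$, depending on $z$ and $c$, and a function $g$ as in Lemma~\ref{lem:band}, such that
  \begin{gather*}
    \norm{Y_0-(\Phi',-c\Phi'')}_0+\norm{\sT Y_1-Y_0}_0\lesssim\nu,\\
    [\sT Y_0,\xi]=\nu\Re\int\overline g\,b\,dk+O(\nu^2)\norm\xi .
  \end{gather*}
\end{lemma}

\begin{proof}
Let $Y:=\Phi'+W'$. We remove the tail of $Y$ by a superposition of the waves $e_k$:
\begin{equation*}
  Y_0:=(Y,-cY')-E,\qquad E:=\Re\int\frac{\beta\,\chi_0(k-k_c)}{k-k_c+i0}\,e_k\,dk,
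\end{equation*}
where $\chi_0\in C_c^\infty(-1,1)$ and $\chi_0(0)=1$. Up to rapidly decaying terms, $E$ vanishes for $z>0$ and equals
$\Re(-2\pi i\beta e_{k_c})$ for $z<0$. So the tails cancel if
$2\pi\beta\,m(-\infty,k_c)=-(2\omega)^{1/2}k_cB_c$, and then $\beta=O(\nu)$. By~\eqref{eq:W},
\begin{equation*}
  Y_0-(\Phi',-c\Phi'')=\Re\big(e^{ik_cz}(a_1,a_2)\big)+(\tilde v',-c\tilde v''),
\end{equation*}
with $a_1$ and $ha_2$ of order $\eps$ in $\sS$. Since $\omega(k_c)$ is comparable to $1/h$, this is $O(\nu)$ in
$\norm\cdot_0$. For the same reason $\norm{(0,\partial_cG)}_0\lesssim\nu$. By~\eqref{eq:modes},
$\sT_cY_1=(\Phi',-c\Phi''-\partial_cG)$, so~\eqref{eq:frozen} gives the bound on $\sT Y_1-Y_0$.

By~\eqref{eq:modes} and the equation for $W$, $\sT_c(Y,-cY')=(0,V'W-\mu_cZ')$. By~\eqref{eq:cosU}, the last term
of~\eqref{eq:frozen} for $a=Y_0$ is $(0,-V'W)+O(\eps^2)$. So $\sT Y_0=-\sT_cE+O(\eps^2)$ in $\norm\cdot_0$. In $\sT_cE$, the
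terms $\tilde\rho_k$ from~\eqref{eq:ek} contribute $O(\nu^2)$, and the factor $\Omega(k)$ cancels the pole. This gives the
last formula.
\end{proof}

A change in the speed of the dislocation displaces it, in the long run, by a very large amount. The next lemma describes
the perturbation which belongs to a prescribed displacement $y(t)$. Each part of the wake is displaced by the value which
$y$ had when that part was emitted.

\begin{lemma}
  \label{lem:shift}
  There is a linear map $y\mapsto\Xi[y]$, defined for $y\in H^2(0,T')$ with $y(0)=\dot y(0)=0$, such that $\Xi[y](t)$
  depends continuously on $y|_{[0,t]}\in C^1$, $\norm{\Xi[y]}_\gamma\leq\eps^{-6}\norm{\ddot y}_\gamma$, and
  \begin{equation*}
    \norm{\sT\Xi[y]-\ddot yY_1}_\gamma\lesssim(\Gamma^{-1}+h^{1/2})\norm{\ddot y}_\gamma .
  \end{equation*}
\end{lemma}

\begin{proof}
Extend $y$ by zero to $t<0$. Note that
\begin{equation}
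  \label{eq:hardy}
  \gamma^2\norm y_\gamma\leq\gamma\norm{\dot y}_\gamma\leq\norm{\ddot y}_\gamma,\qquad
  \Big\lVert\Big(\int_0^ta^2\Big)^{1/2}\Big\rVert_\gamma\leq\gamma^{-1/2}\norm a_\gamma .
\end{equation}
Let $\tilde y$ be the convolution of $y$ with a smooth kernel which is supported in $[1,2]$ and reproduces affine
functions. Let
\begin{equation*}
  \tilde r:=\Re\Big((\partial_cB_c)(s)\,\big(\sJ(s,s)/\sJ(s,t)\big)^{1/2}e^{i\vartheta}\Big),
\end{equation*}
with the same cut-off as $r$, and define
\begin{gather*}
  \varrho[y]:=-\tilde y(s)r_x+\dot{\tilde y}(s)\tilde r,\qquad
  \Xi_1[y]:=-y(t)(U_x-Hr_x)+\dot y(t)\partial_c(\Phi+v_1)+H\varrho[y],\\
  \Xi_2[y]:=\partial_t\Xi_1[y]-\ddot y(t)\partial_c(\Phi+v_1).
\end{gather*}
The bound on $\Xi[y]$ follows from~\eqref{eq:hardy}. With $\sP_r:=\partial_t^2-\Delta_h+\cos(u_*+r)$, we have
\begin{equation*}
  \sT\Xi[y]=\ddot y\,\big(Y_1+O_*(\eps)\big)+\big(0,\ H\sP_r\varrho[y]+\ell[y]\big).
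\end{equation*}
Here the $O_*(\eps)$ term is localised, and $\ell[y]=y(t)a_0+\dot y(t)a_1+(\sP H-H\sP_r)\varrho[y]$, where $a_0$, $a_1$ and
the coefficients of $\sP H-H\sP_r$ are localised.

\emph{The wake.} Only $s\geq0$ matters, where the cut-off plays no role. There, by~\eqref{eq:transport}, each of the
functions $g=r_x$ and $g=\tilde r$ is a first harmonic with an amplitude of size $O(\eps)$ and gradient $O(\eps\nu^2)$, plus
terms which are $O(\eps^3)$ together with their first derivatives. As $\omega\omega'=h^{-1}\sin hk$, it follows that
\begin{equation*}
  2\cg(s)g_t+h^{-1}\big(g(x+h)-g(x-h)\big)=O(\eps\nu^2).
\end{equation*}
A function $a$ of $s$ satisfies $a_t=-\cg(s)a_x$. So by Taylor's formula, $\sP_r(ag)-a\sP_rg$ is bounded by
$C\eps(\nu^2\abs{a_x}+\abs{\nabla^2a})$, evaluated within distance $h$ of $x$. Moreover
$\sP_rr_x=\partial_x\sN(u_*+r)$ and $\sP_r\tilde r=O(\eps^3)$. Hence
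\begin{equation*}
  \abs{H\sP_r\varrho[y]}^2\lesssim\int_{s-3}^s\big(\eps^2\ddot y^2+\eps^2\nu^4\dot y^2+\eps^{2N}y^2\big).
\end{equation*}
We sum over $x$, using $s_x\gtrsim1$. By~\eqref{eq:hardy}, the weighted norm of $H\sP_r\varrho[y]$ is at most
$C\eps\gamma^{-1/2}\norm{\ddot y}_\gamma\leq Ch^{1/2}\norm{\ddot y}_\gamma$.

\emph{The localised terms.} Fix $t_0$ and write $y=y(t_0)+\dot y(t_0)(t-t_0)+y_2$. The formulas above make sense for each
summand. At time $t_0$,
\begin{equation*}
  \abs{\ell[y_2]}\leq\eps h^{-C}\jb z^{-3}\int_{t_0-C\jb z}^{t_0}\abs{\ddot y},
\end{equation*}
which contributes $\eps h^{-C}\norm{\ddot y}_\gamma$. Since $\Xi_1[1]=-U_x$, we have $\ell[1]=O(\eps^N)$ in $\ell^2$.
Finally,
\begin{equation*}
  \Xi_1[t-t_0]=-(t-t_0)U_x+U_1,\qquad U_1:=\partial_c(\Phi+v_1)+H\big((t-s)r_x+\tilde r\big).
\end{equation*}
Since $\ell[t-t_0]$ is localised, we may compute it modulo terms which are $O_*(\eps^3)$ times a power of $\jb z$. Modulo
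such terms, $U$ equals $U_2:=u_*+\Phi+W+\eps^2w_2$. Also $t-s=-z/(c-\cg)$ to the required order, and
$\partial_ck_c=-k_c/(c-\cg)$. So $U_1$ equals $\partial_cU_2$, where $v_2$ and $B_2$ are held fixed. Therefore, at time $t_0$,
\begin{equation*}
  \ell[t-t_0]\equiv\sP U_1-2U_{xt}\equiv\partial_c\big(c^2U_2''-\Delta_hU_2+\sin U_2\big)-\dot c\,\partial_cZ
  \equiv\eps^2\partial_c\mathcal R,
\end{equation*}
with $\mathcal R$ from~\eqref{eq:R}, and $c'$ held fixed as well. By the bounds on $g_c$, $v_2$ and $B_2$, we have
$\partial_c\mathcal R=O(1/h)$ in $\ell^2$. So this term contributes
$C\nu^2\norm{\dot y}_\gamma\leq C\Gamma^{-1}\norm{\ddot y}_\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Subtracting a homogeneous solution which is cut off in $0\leq t\leq1$, we may assume $\eta(0)=0$. Let $F:=\sT\eta$ and
\begin{equation*}
  \xi:=\eta-\Xi[y],\qquad p:=[Y_0,\xi],\qquad q:=[Y_1,\xi],\qquad \theta:=\Gamma^{1/4}\nu .
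\end{equation*}
We define $y$ by $y(0)=\dot y(0)=0$ and
\begin{equation}
  \label{eq:feedback}
  [Y_0,Y_1]\,\ddot y=[\sT Y_0,\xi]+2\theta p+\theta^2q .
\end{equation}
Since $[Y_0,Y_1]=-P'+o(1)$, this is a linear retarded equation for $y$, which is solved by iteration. We have
$\sT\xi=F_1-\ddot yY_1$, where by Lemma~\ref{lem:shift}
\begin{equation*}
  \norm{F_1}_\gamma\lesssim\norm F_\gamma+(\Gamma^{-1}+h^{1/2})\norm{\ddot y}_\gamma .
\end{equation*}
Put $\mathcal Y:=\norm{\ddot y}_\gamma+\norm F_\gamma$, so that $\norm{\sT\xi}_\gamma\lesssim\mathcal Y$. By~\eqref{eq:feedback} and
Lemma~\ref{lem:Y0},
\begin{equation*}
  \dot q=p+O(\nu\norm\xi+\norm{F_1}),\qquad \dot p=-2\theta p-\theta^2q+O(\norm{F_1}).
\end{equation*}
This is a damped oscillator, and so
\begin{equation}
  \label{eq:pq}
  \theta\norm q_\gamma+\norm p_\gamma\lesssim\nu\norm\xi_\gamma+\theta^{-1}\norm{F_1}_\gamma .
\end{equation}
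We insert this and Lemmas~\ref{lem:band} and~\ref{lem:Y0} in~\eqref{eq:feedback}, and obtain
$\norm{\ddot y}_\gamma\lesssim\theta\nu\norm\xi_\gamma+\Gamma^{-1/2}\mathcal Y+\norm{F_1}_\gamma$. For large $\Gamma$ it follows that
\begin{equation}
  \label{eq:Ybound}
  \mathcal Y\lesssim\Gamma^{1/4}\nu^2\norm\xi_\gamma+\norm F_\gamma .
\end{equation}
Now Lemma~\ref{lem:band} and~\eqref{eq:pq} give
\begin{equation*}
  \norm b_\gamma+\norm q_\gamma\lesssim\Gamma^{-1/4}\norm\xi_\gamma+\nu^{-2}\norm F_\gamma,
\end{equation*}
and~\eqref{eq:Edot} gives
\begin{equation*}
  \int_0^{T'}e^{-2\gamma t}\abs{\sE(\xi)}\,dt\lesssim\gamma^{-1}\big(\nu^2\norm\xi_\gamma^2+\norm\xi_\gamma\mathcal Y\big)
  \lesssim\Gamma^{-3/4}\norm\xi_\gamma^2+\nu^{-2}\norm\xi_\gamma\norm F_\gamma .
\end{equation*}
We fix $\Gamma$ large. Then~\eqref{eq:coercive} yields $\norm\xi_\gamma\lesssim\nu^{-2}\norm F_\gamma$, and
by~\eqref{eq:Ybound} and Lemma~\ref{lem:shift}, $\norm\eta_\gamma\lesssim\eps^{-6}\norm F_\gamma$. The bound on the propagator
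over unit times turns this into a pointwise estimate, with the loss of a power of $h$. It remains to note that
$e^{\gamma T}\leq e^{C/h}\leq\eps^{-C'}$.
\end{proof}

\subsection{Conclusion of the proof}

Choose an integer $N\geq2C_1+6$ and take $U$ from Proposition~\ref{prop:approx}. At $t=0$, the function $r$ has a support
of length $O(h^4\eps^{-2})$ and first derivatives of size $O(\eps)$. So its energy norm is $O(h^2)$, and $(U,U_t)$ is
within $Ch^2$ of $(u_*+K_{c_0},-c_0K_{c_0}')$. We take the ball of radius $e^{-C/h}\leq\eps^N$ around $(U,U_t)|_{t=0}$.

A solution $u$ with data in this ball exists for all time, as the nonlinearity is Lipschitz. The pair
$\eta:=(u-U,u_t-U_t)$ satisfies $\norm{\sT\eta}\lesssim\eps^N+h^{-1/2}\norm\eta^2$. On any interval $[0,T']$ with $T'\leq T$ on
which $\norm\eta\leq\eps^{C_1+3}$, Proposition~\ref{prop:linear} improves this bound to $Ch^{-1/2}\eps^{C_1+6}$. By
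continuity, it holds on $[0,T]$. In particular $\abs{u-U}\leq\eps^2$. Now~\eqref{eq:shape} and~\eqref{eq:radcond} can be
read off from~\eqref{eq:U}, since localised terms are negligible for $\abs z\geq\eps^{-1/4}$, and
$\abs{r-\Re(B_ce^{ik_cz})}\leq h^{-C}\eps^2$ for $-\eps^{-1/2}\leq z\leq0$. \qed

\section{Terminal velocity and free motion}
\label{sec:consequences}

We evaluate~\eqref{eq:newton} in the two situations mentioned in the introduction.

\begin{theorem}
  \label{theo:consequences}
  The dislocations of Theorem~\ref{theo:main} have the following properties.
  \begin{enumerate}
  \item[(i)] Let $c_0\leq c_\infty$ in $I$, and let $2\pi f=R_h(c_\infty)$. Then
    \begin{equation*}
      P(\dot X(t))=\min\{P(c_0)+2\pi ft,\ P(c_\infty)\}+O(h)\qquad\text{for }0\leq2\pi ft\leq\tau_1 .
    \end{equation*}
    If $2\pi ft$ exceeds $P(c_\infty)-P(c_0)$ by a fixed amount, then $\dot X-c_\infty$ is exponentially small in $1/h$.
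  \item[(ii)] Let $f=0$ and $T_0:=hP'(c_0)/(\abs{\Sigma'(c_0)}R_h(c_0))$. Then $T$ is comparable to $T_0/h$, and
    \begin{equation*}
      \dot X(t)=c_0-\frac{(1+o(1))\,h}{\abs{\Sigma'(c_0)}}\log\Big(1+\frac t{T_0}\Big)+O(\eps^{1/2})
      \qquad\text{for }0\leq t\leq T .
    \end{equation*}
  \end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $p:=P_h(c_\infty)-P_h(\bar c)\geq0$, as a function of $\tau=2\pi ft$. By~\eqref{eq:drag},
$-1\leq p'\leq-1+e^{-p/(Ch)}$. Integration gives
\begin{equation*}
  \max\{p(0)-\tau,0\}\leq p(\tau)\leq Ch\log\big(1+e^{(p(0)-\tau)/(Ch)}\big),
\end{equation*}
which implies both claims.

(ii) We have $\frac d{dt}R_h(\bar c)^{-1}=R_h'/(P_h'R_h)=O(1/h)$. So $R_h(c_0)/R_h(\bar c)=O(1/h)$ on $[0,T]$, and
$c_0-\bar c=O(h\abs{\log h})$ by~\eqref{eq:drag}. The same identity now gives
$R_h(c_0)/R_h(\bar c)=1+(1+o(1))t/T_0$. Take logarithms and use~\eqref{eq:drag} once more.
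\end{proof}

By (i), a force $f=e^{-\Sigma(c)/h}$ drives the dislocation to a terminal speed which tends to $c$ as $h\to0$, whichever
smaller speed in $(c_*,c)$ it starts from. We remark that $\Sigma(1/2)=10.3\ldots>\pi^2$, whereas the Peierls barrier
which pins a dislocation at rest is of order $e^{-\pi^2/h}$ up to powers of $h$; see~\cite{BK}. At half the speed of
sound, the force that keeps a dislocation moving is thus exponentially smaller than the Peierls force.

\appendix
\section{Appendix}

We construct the distorted plane waves used in Subsection~\ref{sec:linear}. In the moving frame, a wave number $k\in\sB$
has the same frequency as some wave numbers on the other branch of the dispersion relation. The point is to bound the
coupling to them, at $k=k_c$, with the exact exponent and power of $h$.

\begin{proposition}
  \label{prop:waves}
  For $k\in\sB$ there is a function $m(z,k)$ with $m-1=O(h)$ uniformly and $m_z=O(h)$ in $\sS$, together with all
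  derivatives $\partial_k^i(h\partial_c)^j$, such that
  \begin{equation*}
    \rho_k:=\big((i\Omega(k)+c\partial_z)^2-\Delta_h+1-V\big)(e^{ikz}m)
  \end{equation*}
  satisfies $\norm{\partial_k^j\rho_k}_{\ell^2}\lesssim h^{-1}\eps_ce^{-\delta(k-k_c)}$ for some $\delta>0$ and all $j$, on
  every translate of $h\ZZ$.
\end{proposition}

\begin{proof}
\emph{Step 1: the symbol.} At the wave number $l=k-q$, the constant coefficient part of the operator has the symbol
\begin{equation*}
  d(q):=\omega(l)^2-(\Omega(k)+cl)^2=\big(\Omega(l)-\Omega(k)\big)\big(\omega(l)+\omega(k)-cq\big).
\end{equation*}
Let $a:=k-k_c$, $q_0:=k_c+\delta_1a$ and $p:=q_0-q$, so that $l=p+(1-\delta_1)a$. We claim that, for small $\delta_1>0$ and
large $p_0$,
\begin{equation}
  \label{eq:d}
  \frac1{\abs d}\leq\frac{1+C/p}{(1-c^2)p^2}+\frac{Ch}{\jb q}\qquad(p\geq p_0,\ \abs q\geq1).
\end{equation}
There is $\theta<1$ with $\abs{\omega'(k)}\leq\abs{\cos(hk/2)}\leq\theta$ on $\sB$. Suppose first that $h(l+\abs a)$ is
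small. The two factors of $d$ are at least $(1-c)l-Ch^2l^3-C$ and $(1+c)l-(c+\theta)a-Ch^2l^3-C$. For small $\delta_1$ they
are therefore $\gtrsim p+\abs a$, and at least $(1\mp c)p\,(1-C/p-Ch^2p^2)$. This gives~\eqref{eq:d} in that region.

In the remaining region we show that $\abs d\gtrsim\abs q(h^{-1}+\abs q)$. This is clear if $h\abs q$ is large. Otherwise
rescale all wave numbers and frequencies by $h$ and let $h\to0$, so that $\omega$ becomes $\omega_0=2\abs{\sin(\cdot/2)}$.
Let $l\geq a$ and $l>0$. By~\eqref{eq:band} and the choice of $\delta_0$, the first factor vanishes only at $q=0$, and this
zero is simple. The second factor is positive for $q<0$. For $0\leq q\leq\kappa$ we have
$cq\leq\omega_0(q)\leq\omega_0(k)+\theta\omega_0(l)$, so it is at least $(1-\theta)\omega_0(l)>0$. By compactness the bound
extends to $l\geq(1-\delta_1)a$ and to small $h$. This proves~\eqref{eq:d}.

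At fixed $q$, derivatives of $d$ with respect to $\partial_k$ and $h\partial_c$ are $O(p+\abs a)$ in the first region and
$O(\abs q)$ in the second. So any such derivative of $\chi(p/p_0)/d$ is $O((p^{-1}+h)/\abs d)$.

\emph{Step 2: existence.} Writing $p'=q_0-q'$, define
\begin{equation*}
  (\sK g)(q):=\frac1{2\pi}\,\mathrm{p.v.}\!\int\widehat V(q-q')\frac{\chi(p'/p_0)}{d(q')}g(q')\,dq' .
\end{equation*}
For $\abs q\leq1$, $q/d$ and its derivatives are $O(h)$. By~\eqref{eq:d}, $\sK$ has norm $O(p_0^{-2}+h)$ with respect to
$\sup e^{\sigma\abs q/4}(\abs g+\abs{g'})$. So $g=\widehat V+\sK g$ has a solution, given by iteration, and all its
derivatives are bounded in this norm. Put
\begin{equation*}
  m:=1+\frac1{2\pi}\,\mathrm{p.v.}\!\int e^{-iqz}\frac{\chi(p/p_0)}{d(q)}g(q)\,dq .
\end{equation*}
The bounds on $m$ follow, as $q/d=O(h)$ for $q\leq q_0/2$. Moreover $\widehat{Vm}(-q)=g(q)$, so
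\begin{equation}
  \label{eq:rho}
  \rho_k=-\frac1{2\pi}\int e^{i(k-q)z}\big(1-\chi(p/p_0)\big)g(q)\,dq .
\end{equation}

\emph{Step 3: a majorant.} For a large constant $\Lambda$ and $0\leq q\leq q_0-p_0$, let
\begin{equation*}
  \mathsf e:=(1+q)e^{\Lambda hq}\varpi(q),\qquad S:=\mathsf e\,(p^{-1}+p^{-3/2}),\qquad S^\flat:=\mathsf e\,(p^{-3/2}+h).
\end{equation*}
Extend $S$ and $S^\flat$ to $q<0$ by their values at $0$, which are comparable to $h$. We claim that there is $\delta_2>0$
with the following property. If $\abs g\leq S$ for $p\geq p_0$, and $\abs{g'}\leq h$ on $[-1,1]$, then
\begin{equation}
  \label{eq:super}
  \abs{\sK g}\leq S-\delta_2S^\flat\quad\text{for }p\geq p_0,\qquad \abs{(\sK g)'}\leq h/2\quad\text{on }[-1,1].
\end{equation}
For $q\leq1$, both $\sK g$ and its derivative are $O(h^2)$. Let $q\geq1$ and $t:=q-q'=p'-p$. By~\eqref{eq:ft} and
Proposition~\ref{prop:core}(i),
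\begin{equation*}
  \frac{\abs{\widehat V(t)}\,\varpi(q')}{2\pi\varpi(q)}\leq\big(2(1-c^2)t+Ch^2t^3\big)\mathbf 1_{t\geq0}+Ce^{-\sigma\abs t/2}
  \qquad(q'\geq0).
\end{equation*}
For $t\geq0$, the factor $(1+q')e^{\Lambda hq'}$ is at most $e^{-\Lambda ht}$ times its value at $q$. So the leading terms here
and in~\eqref{eq:d} contribute to $\abs{\sK g}/\mathsf e$ at most
\begin{equation*}
  \int_0^\infty\frac{2t}{p'^2}\big(p'^{-1}+p'^{-3/2}\big)e^{-\Lambda ht}dt
  \leq\frac1p-C^{-1}\min\Big\{\frac1p,\Lambda h\Big\}+\frac8{15}p^{-3/2}.
\end{equation*}
As $p\lesssim1/h$, this leaves a margin $\gtrsim p^{-3/2}+h$, uniformly in $\Lambda\geq1$. The other contributions to
$\abs{\sK g}/\mathsf e$ are the following. The term $C/p$ in~\eqref{eq:d} gives $O(p^{-2})$. The term $e^{-\sigma\abs t/2}$
gives $O(p^{-3}+h^2)$, because $p\jb q\gtrsim1/h$. The region $q'\leq1$ gives $O(h^2)$. The terms $h^2t^3$ and $h/\jb{q'}$
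give at most
\begin{equation*}
  \frac{Ch}{1+q}\int_0^q\frac{t}{p+t}\,e^{-\Lambda ht}dt\lesssim\frac h\Lambda,
\end{equation*}
because $t/(p+t)\leq q/q_0\lesssim hq$. For $p_0$ and $\Lambda$ large, all these are smaller than the margin,
and~\eqref{eq:super} follows.

Since $\abs{\widehat V}\lesssim h^{-1}S^\flat$, the bound $\abs g\leq Ch^{-1}S$, together with $\abs{g'}\leq C$ on $[-1,1]$, is
preserved by the iteration if $C$ is large. The derivative $\partial_k^jg$ solves the same equation with another source.
By induction and the last remark of Step 1, this source is $O(h^{-1}S(p^{-1}+h))$, which is $O(h^{-1}S^\flat)$. So
$\partial_k^jg$ obeys the same bound.

\emph{Step 4: the remainder.} For $p\leq2p_0$, insert this bound and~\eqref{eq:d} in $g=\widehat V+\sK g$, and put
derivatives in $q$ on $\widehat V$. This gives
\begin{equation*}
  \abs{\partial_q^i\partial_k^jg}\lesssim h^{-2}\jb p\,\varpi(q)
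  \lesssim h^{-1}\eps_c\,e^{-\sigma\delta_1a/2}\jb p\,e^{-\sigma\abs p/2}.
\end{equation*}
In view of~\eqref{eq:rho}, the proposition follows.
\end{proof}

\end{document}
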